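\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{Tight Bounds for High-Precision Dimension Reduction in $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dimension reduction is a basic tool in the design of geometric algorithms. Its limits are known in Euclidean space, but not in $\ell_1$. Every $n$-point subset of $\ell_1$ embeds with distortion $1+\eps$ into $O(n/\eps^2)$ dimensions (Newman--Rabinovich'13), and $n^{1-O(1/\log(1/\eps))}$ dimensions are sometimes necessary (Andoni--Charikar--Neiman--Nguyen'11, Regev'13). These bounds leave the role of the precision undetermined: the first grows quadratically in $1/\eps$, and the second never exceeds $n$.

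We improve both bounds and show that the optimal dimension is $\Theta(\min\{n/\eps,n^2\})$ for all $\eps\le 1/(5\log n)$. The upper bound holds for every $\eps\le1$, and also in $\ell_p$ for $1\le p\le 2$. For larger $\eps$, we raise the lower bound to $n^{1-O(\eps\log(1/\eps))}$. The upper bound resembles a construction from recent work on streaming attention (Chen et al.'26), in which recursive recentering and rescaling shrinks the feature vectors given to a discrepancy algorithm. The lower bounds cancel the low-degree part of the distance and use the \texttt{INDEX} problem with side information.
\end{abstract}

\tableofcontents

\section{Introduction}

Dimension reduction replaces high-dimensional vectors by short ones that have nearly the same pairwise distances. It is a standard first step in similarity search and clustering, and a central topic in the theory of metric embeddings~\cite{Nao18}. Formally, one is given a set $X\subset L_p$ of at most $n$ points, and seeks a map $F:X\to\R^k$, not necessarily linear, such that
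\begin{equation}\label{eq:dist}
\|x-y\|_p\le\|F(x)-F(y)\|_p\le(1+\eps)\|x-y\|_p\qquad\text{for all }x,y\in X.
\end{equation}
Let $k_p(n,\eps)$ be the least $k$ for which such a map always exists.

For $p=2$, the Johnson--Lindenstrauss lemma~\cite{JL84} gives $k_2(n,\eps)=O(\eps^{-2}\log n)$. The lower bounds of~\cite{LN17,AK17} and the recent upper bound of~\cite{Jai26} determine $k_2(n,\eps)$ up to constants for all $n$ and $\eps$. For fixed $\eps$ and $1<p<\infty$, a recent preprint~\cite{Ope26} gives $k_p(n,\eps)=n^{o(1)}$. The case $p=1$ behaves differently. It is also of special interest, since $\ell_1$ metrics are exactly the nonnegative combinations of cuts.

Ball~\cite{Bal90} showed that $\binom n2$ dimensions suffice for an isometric embedding, and that quadratic dimension is needed for this when $1\le p<2$. Embedding the whole linear span of $X$ gives $k_1(n,\eps)=O(\eps^{-2}n\log n)$~\cite{Tal90}. For linear spans, the factor $\eps^{-2}$ is necessary up to logarithms~\cite{LWW21,Li26}. Newman and Rabinovich~\cite{NR13} applied spectral sparsification~\cite{BSS12} to the cuts of $X$ and obtained the best upper bound known to us,
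\[
k_1(n,\eps)=O\left(\frac{n}{\eps^2}\right).
\]
In the other direction, Brinkman and Charikar~\cite{BC05} proved that polynomial dimension is needed at every constant distortion (see also~\cite{LN04}). For small $\eps$ their bound is $n^{1/2-O(\eps\log(1/\eps))}$. Andoni, Charikar, Neiman and Nguyen~\cite{ACNN11} improved it to
\[
k_1(n,\eps)\ge n^{1-O(1/\log(1/\eps))},
\]
and Regev~\cite{Reg13} gave a short information-theoretic proof.

These results show that the dependence on $n$ is nearly linear for small $\eps$, but they do not determine the dependence on $\eps$. At $\eps=n^{-1/2}$, for instance, they leave the whole range from $\Omega(n)$ to $O(n^2)$ open.

\subsection{Our results}

Logarithms are to base two. We have two main results.

\paragraph{Scaling with $\eps$:} For every $\eps\le 1/(5\log n)$,
\[
k_1(n,\eps)=\Theta\left(\min\left\{\frac n\eps,\;n^2\right\}\right),
\]
with absolute constants. In the example above, the answer is $\Theta(n^{3/2})$. The upper bound holds for every $\eps\le 1$, so it improves on~\cite{NR13} by a factor of order $1/\eps$. It is obtained by selecting and reweighting coordinates.

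\paragraph{Scaling with $n$:} For every $\eps\le 1/3$,
\[
k_1(n,\eps)=\Omega\left(n^{1-O(\eps\log(1/\eps))}\right).
\]
For example, distortion $1.01$ requires $\Omega(n^{0.88})$ dimensions. Compared with~\cite{ACNN11,Reg13}, the loss in the exponent drops from $1/\log(1/\eps)$ to $\eps\log(1/\eps)$. This bound does not match our upper bound for constant $\eps$, and we do not determine $k_1(n,\eps)$ in that regime.

\medskip
We also settle two related questions. The number of cuts needed to approximate an $\ell_1$ metric, which is the quantity bounded in~\cite{NR13}, is $\Theta(\min\{n/\eps,n^2\})$ for \emph{all} $\eps\le1/10$. For each fixed $1\le p<2$, Ball's quadratic bound has the right order if and only if $\eps=O(1/n)$.

\section{Technical Overview}

We work with the following class of distances.

\begin{definition}[Negative type]
A function $d:X\times X\to\R_{\ge0}$ has \emph{negative type} if there is a map $\psi$ from $X$ to a real Hilbert space with $d(u,v)=\|\psi(u)-\psi(v)\|^2$ for all $u,v$.
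\end{definition}

One example is the contribution $|u_i-v_i|$ of a single coordinate to the $\ell_1$ distance. Another is the \emph{cut metric} $|\one_S(u)-\one_S(v)|$ of a set $S\subseteq X$.

Our approach is related to the work of Chen, Feng, Indyk, Kapralov, Kochetkova and Prokhorov~\cite{CFI+26} on streaming attention. They build coresets for a kernel by discrepancy minimization, following~\cite{PT20}, with an error governed by the feature norms of keys and queries. They reduce these norms by partitioning the data recursively, recentering each part, and rescaling keys and queries in opposite directions. Their lower bounds use side information to cancel the low-degree part of the kernel. We follow them in applying discrepancy to a kernel. Our recentering and rescaling and our lower bounds resemble theirs, although we use none of their theorems.

\subsection{High precision regime (small $\eps$)}

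\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that for all $n\ge4$ and $0<\eps\le1$,
\[
k_1(n,\eps)\le C\min\{n/\eps,\,n^2\}.
\]
If $\eps\le 1/(5\log n)$, then also
\[
k_1(n,\eps)\ge 10^{-3}\min\{n/\eps,\,n^2\}.
\]
\end{theorem}

\begin{remark}
The versions for cuts and for $\ell_p$ are Theorems~\ref{th:cuts} and~\ref{th:lp}.
\end{remark}

\paragraph{Our techniques: upper bound.}
We treat the $N$ coordinates as keys and the pairs of points as queries. Write $d=\sum_{i\le N}d_i$, where $d_i(u,v)=|u_i-v_i|$. Suppose first that all distances lie between $1$ and $2$. Fix a center $o\in X$, and give key $i$ the feature matrix
\[
M_i(u,v)=\tfrac12\bigl(d_i(u,o)+d_i(v,o)-d_i(u,v)\bigr).
\]
These matrices are positive semidefinite and their traces sum to at most $2n$. Hence half of them have Frobenius norm at most $4n/N$. A partial coloring now removes a constant fraction of the keys, while changing each entry of $\sum_iM_i$ by $O(n/N)$. Every distance is a fixed combination of three entries, so we can repeat until $N\approx n/\eps$.

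Using a partial coloring as a vector of weight changes follows~\cite{RR20}. A linear dependence on $1/\eps$ was known for fixed quadratic queries to a graph Laplacian~\cite{ACK+16,CGP+18}, including by discrepancy methods~\cite{LWZ25}, with additional factors that grow with $n$.

\paragraph{Recenter and rescale.}
A single center fails when distances vary, because the error for a close pair depends on its distance to the center. Giving every pair its own center raises the total trace to order $n^2$.

We instead take the centers from the random hierarchy of Thorup and Zwick~\cite{TZ05,TZ06}. Level $j$ has about $n/72^j$ centers. A pair is moved to nearby centers, one level at a time, and its length grows by a factor of at most $3$ per level. There may be $\log n$ levels, so the resulting path can be very long. Rescaling repairs this: we multiply the level-$j$ part of each key by $4\cdot6^j$ and divide the level-$j$ part of each query by the same factor. The query then has $\ell_1$ norm at most $1$. The total trace of the keys remains $O(n)$, because $6^2<72$. No logarithmic factor is lost.

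\paragraph{Our techniques: lower bound.}
Consider the rows and columns of an $m\times m$ grid, with $m\approx1/(10\eps)$, as points in Hamming space. A row and a column are at distance $2m-2$. The term $2m$ is the degree-one part of the distance, and the term $-2$ records their one common cell. We cancel the degree-one part using the distances to the empty set. What remains is the overlap of the two images, which is determined up to $\pm\eps m$. From these overlaps we deduce that the grid occupies $\Omega(m^2)$ coordinates. This is a robust analogue of the isometric lower bounds in~\cite{Bal90}.

To obtain $nm$ dimensions, we must stop $n/m$ different grids from sharing coordinates. We place the grids along a geodesic path and add one point for each dyadic interval of the path. That point completes a square, and squares are rigid in $\ell_1$. The two halves of the interval must then use disjoint coordinates, up to an $O(\eps)$ fraction of their mass. Over all scales the loss is $O(\eps\log n)$.

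\subsection{Low precision regime (large $\eps$)}

Let $H_2$ denote the binary entropy function.

\begin{theorem}\label{th:large}
For all $n\ge4$ and $0<\eps\le1/3$,
\[
k_1(n,\eps)\ge\tfrac1{12}\,n^{1-H_2(3\eps/2)}.
\]
\end{theorem}

\paragraph{Side information.}
When $\eps\log n$ is large, we cannot simply add up the losses over the scales. Instead, we view a step of the path as an $L$-bit string and a random coordinate of its image as a message. Given the first $\ell-1$ bits as side information, the message reveals bit $\ell$ with error $O(\eps)$. So the message carries almost $L$ bits.

This information-theoretic step is Regev's~\cite{Reg13}, and the improvement comes from the point set. The diamond graph of~\cite{BC05} recurses on all four sides of each square, and needs about $4^L$ points for $L$ bits. Rigidity lets us recurse on only two sides, so $2^{L+1}$ points suffice.

\section{Open Problems}
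\begin{itemize}
\item Constant distortion: is $k_1(n,\eps)=o(n)$ for every fixed $\eps>0$? By Theorem~\ref{th:main}, sublinear dimension is impossible for $\eps\le1/(5\log n)$. By Theorem~\ref{th:cuts}, it cannot be achieved with one cut per coordinate.
\item Other norms: for $1<p<2$, Theorem~\ref{th:lp} identifies the precision at which the dimension becomes quadratic. What is the order of $k_p(n,\eps)$ when $\eps=n^{-a}$ and $0<a<1$?
\end{itemize}

\section{Preliminaries}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$ and identify sets with their indicator vectors, so the $\ell_1$ distance between sets is $|S\triangle T|$. For vectors, $x\wedge y$ and $x\vee y$ are the coordinatewise minimum and maximum, and inequalities are coordinatewise.

\subsection{Finite subsets of $L_p$}

\begin{proposition}[\cite{Bal90}]\label{prop:ball}
For $1\le p<\infty$, every $n$-point subset of $L_p$ embeds isometrically into $\ell_p^{\binom n2}$.
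\end{proposition}

\begin{proposition}[\cite{Sch38}]\label{prop:sch}
For $0<p\le2$, the function $(s,t)\mapsto|s-t|^p$ on $\R\times\R$ has negative type.
\end{proposition}

\subsection{Partial coloring}

\begin{theorem}[\cite{LM15}]\label{th:lm}
Let $v_1,\dots,v_D\in\R^s$ and $c_1,\dots,c_D\ge0$ satisfy $\sum_r\exp(-c_r^2/16)\le s/16$. Then there is $\chi\in[-1,1]^s$ with at least $s/2$ entries in $\{-1,1\}$ such that $|\langle\chi,v_r\rangle|\le c_r\|v_r\|_2$ for all $r$.
\end{theorem}

The statement in~\cite{LM15} gives $s/2$ entries of absolute value at least $1-\delta$, for arbitrarily small $\delta>0$. The form above follows by compactness. We use a standard consequence.

\begin{corollary}\label{cor:color}
Let $M_1,\dots,M_s\in\R^D$ have Euclidean norm at most $\tau$. Then there is $\chi\in[-1,1]^s$ with at least $s/4$ entries equal to $-1$ such that $\|\sum_i\chi_iM_i\|_\infty\le16\tau$.
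\end{corollary}
\begin{proof}
Let $v_r=(M_i(r))_{i\le s}$, discard the zero vectors, and set $c_r=16\tau/\|v_r\|_2$. Since $e^{-x}\le1/x$,
\[
\sum_r\exp(-c_r^2/16)\le\sum_r\frac{\|v_r\|_2^2}{16\tau^2}\le\frac s{16}.
\]
Apply Theorem~\ref{th:lm}, and replace $\chi$ by $-\chi$ if necessary.
\end{proof}

\subsection{Geometry of $\ell_1$}

For nonnegative vectors $x,y$, the \emph{overlap} $\|x\wedge y\|_1$ is determined by distances:
\begin{equation}\label{eq:overlap}
\|x\wedge y\|_1=\tfrac12\bigl(\|x\|_1+\|y\|_1-\|x-y\|_1\bigr).
\end{equation}
For $x\in\R^k$, let $\hat x=(x^+,x^-)\in\R^{2k}_{\ge0}$ list its positive and negative parts. The map $x\mapsto\hat x$ is an $\ell_1$ isometry that fixes $0$. The linear map $(a,b)\mapsto a-b$ sends $\hat x$ back to $x$ and does not increase $\ell_1$ norms.

\begin{proposition}[Hlawka's inequality]\label{prop:hlawka}
If $a,b,c,d\in\R^k$ and $a+b+c+d=0$, then
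\[
\|a+b\|_1+\|b+c\|_1+\|a+c\|_1\le\|a\|_1+\|b\|_1+\|c\|_1+\|d\|_1 .
\]
\end{proposition}
\begin{proof}
It suffices to treat $k=1$. The left side equals $|a+b|+|a+c|+|a+d|$ and is symmetric in the four numbers. We may therefore assume that $a$ has the largest absolute value, and that $a\ge0$. Then the left side is $3a+b+c+d=2a$. This is at most the right side, since $a\le|b|+|c|+|d|$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}

\begin{theorem*}[Restated from Theorem~\ref{th:main}]
For all $n\ge4$ and $0<\eps\le1$, we have $k_1(n,\eps)\le C\min\{n/\eps,n^2\}$. If $\eps\le1/(5\log n)$, then $k_1(n,\eps)\ge10^{-3}\min\{n/\eps,n^2\}$.
\end{theorem*}

Sections~\ref{sec:ub} and~\ref{sec:lb} contain the two halves of the argument. Section~\ref{sec:together} sets the parameters.

\subsection{Upper Bound}\label{sec:ub}

We prove the following more general statement. Put $C_0=2304$.

\begin{theorem}\label{th:sparse}
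Let $d_1,\dots,d_N$ be functions of negative type on an $n$-point set $X$, let $d=\sum_id_i$, and let $0<\eps\le1$. There are weights $w_i\ge0$, at most $1024\,C_0\,n/\eps$ of them nonzero, such that
\[
d(u,v)\le\sum_iw_id_i(u,v)\le(1+\eps)\,d(u,v)\qquad\text{for all }u,v\in X.
\]
\end{theorem}

\subsubsection{Recenter and rescale}

\begin{lemma}\label{lem:recenter}
Let $(X,\rho)$ be a metric space with $n$ points. There is a finite family of vectors
\[
\phi_e=\lambda_e\,\frac{\one_{x_e}-\one_{y_e}}{\rho(x_e,y_e)}\in\R^X,\qquad e\in E,
\]
with $x_e\ne y_e$ and $\lambda_e>0$, that has the following properties.
\begin{enumerate}
\item $\sum_e\lambda_e^2\le C_0n$.
\item For all $u\ne v$ there is $\alpha\in\R^E$ with $\|\alpha\|_1\le1$ and $(\one_u-\one_v)/\rho(u,v)=\sum_e\alpha_e\phi_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_0=X$, and obtain $A_{j+1}$ from $A_j$ by keeping each point independently with probability $1/72$. Almost surely $A_j$ is eventually empty. We use the convention $\rho(x,\emptyset)=\infty$. If $A_{j+1}\neq\emptyset$ and $x\in A_j$, let $\pi_j(x)$ be a point of $A_{j+1}$ nearest to $x$. The set $E_j$ of level-$j$ edges contains, for each $x\in A_j$:
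\begin{itemize}
\item the pairs $(x,y)$ with $y\in A_j\setminus\{x\}$ and $\rho(x,y)<\rho(x,A_{j+1})$;
\item the pair $(x,\pi_j(x))$, if $\pi_j(x)$ is defined and differs from $x$.
\end{itemize}
Let $E$ be the disjoint union of the sets $E_j$, and put $\lambda_e=4\cdot6^j$ for $e\in E_j$.

\paragraph{Property 1.}
Condition on $A_j$ and fix $x\in A_j$. List $A_j$ in order of distance from $x$, beginning with $x$. Let $Z$ be the number of points that precede the first member of $A_{j+1}$, with $Z=|A_j|$ if there is none. Then $x$ contributes at most $Z$ edges, and $\E Z\le\sum_{i\ge1}(71/72)^i<72$. Hence $\E|E_j|\le72\,n/72^j$ and
\[
\E\sum_e\lambda_e^2\le\sum_{j\ge0}16\cdot36^j\cdot\frac{72\,n}{72^j}=C_0n .
\]
Fix an outcome with finitely many nonempty levels for which the sum is at most $C_0n$.

\paragraph{Property 2.}
Start with $u_0=u$ and $v_0=v$. Given $u_j,v_j\in A_j$, let $\delta_j=\rho(u_j,v_j)$. If $u_j=v_j$, stop. If $E_j$ contains $(u_j,v_j)$ or $(v_j,u_j)$, use that edge and stop.

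In the remaining case, the definition of $E_j$ gives $\rho(u_j,A_{j+1})\le\delta_j$ and $\rho(v_j,A_{j+1})\le\delta_j$. Move to $u_{j+1}=\pi_j(u_j)$ and $v_{j+1}=\pi_j(v_j)$. This uses at most two edges of $E_j$, each of length at most $\delta_j$, and $\delta_{j+1}\le3\delta_j$.

The process stops because the levels run out. It writes $\one_u-\one_v$ as a signed sum of edge vectors $\one_{x_e}-\one_{y_e}$. At most two of them come from level $j$, and each of those has $\rho(x_e,y_e)\le3^j\rho(u,v)$. The resulting coefficients satisfy
\[
\|\alpha\|_1\le\sum_{j\ge0}2\cdot\frac{3^j}{4\cdot6^j}=1.\qedhere
\]
\end{proof}

\subsubsection{One round of compression}

\begin{lemma}\label{lem:compress}
Let $d=\sum_{i=1}^Nd_i$ be a sum of functions of negative type on an $n$-point set. There are weights $w_i\ge0$, at most $7N/8$ of them nonzero, such that for all $u,v$,
\[
\Bigl|\sum_iw_id_i(u,v)-d(u,v)\Bigr|\le\frac{32\,C_0n}{N}\,d(u,v).
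\]
\end{lemma}

\begin{proof}
Write $d_i(u,v)=\|\psi_i(u)-\psi_i(v)\|^2$. Points with $d(u,v)=0$ have the same image under every $\psi_i$, so we may identify them. Then $\rho=\sqrt d$ is a metric, and we apply Lemma~\ref{lem:recenter} to it.

Extend $\psi_i$ linearly to $\R^X$ by $\psi_i(\phi)=\sum_x\phi(x)\psi_i(x)$, and define
\[
M_i(e,f)=\langle\psi_i(\phi_e),\psi_i(\phi_f)\rangle,\qquad e,f\in E.
\]
Each $M_i$ is positive semidefinite, so $\|M_i\|_F\le\tr M_i$. By property 1,
\[
\sum_i\tr M_i=\sum_e\lambda_e^2\sum_i\frac{d_i(x_e,y_e)}{d(x_e,y_e)}=\sum_e\lambda_e^2\le C_0n.
\]
Consequently the set $J$ of indices with $\|M_i\|_F\le\tau:=2C_0n/N$ has size at least $N/2$.

Apply Corollary~\ref{cor:color} to the matrices $(M_i)_{i\in J}$, viewed as vectors, and set $\chi_i=0$ for $i\notin J$. At least $N/8$ entries of $\chi$ equal $-1$, and every entry of $B=\sum_i\chi_iM_i$ has absolute value at most $16\tau$. Put $w_i=1+\chi_i$.

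For $u\ne v$, take $\alpha$ from property 2. Then $d_i(u,v)/d(u,v)=\alpha^{\top}M_i\alpha$ for every $i$. Therefore
\[
\frac{\left|\sum_iw_id_i(u,v)-d(u,v)\right|}{d(u,v)}=|\alpha^{\top}B\alpha|\le16\tau\|\alpha\|_1^2\le\frac{32\,C_0n}{N}.\qedhere
\]
\end{proof}

\subsubsection{Iterating the compression}

\begin{proof}[Proof of Theorem~\ref{th:sparse}]
While the number of summands exceeds $1024\,C_0n/\eps$, apply Lemma~\ref{lem:compress} to the current sum. Absorb the new weights into the summands, and delete the summands of weight zero.

The last round has relative error at most $\eps/32$. The number of summands falls by a factor of at least $8/7$ in each round, so the errors of all rounds sum to at most
\[
\frac\eps{32}\sum_{t\ge0}(7/8)^t=\frac\eps4 .
\]
The final sum thus lies between $(1-\eps/4)\,d$ and $e^{\eps/4}d\le(1-\eps/4)^{-1}d$. Divide all weights by $1-\eps/4$. The theorem follows, since $(1-\eps/4)^{-2}\le1+\eps$ for $\eps\le1$.
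\end{proof}

\subsection{Lower Bound}\label{sec:lb}

\paragraph{The point set.}
Fix integers $m\ge1$ and $M=2^L$ with $L\ge0$, and let $Q=[m]\times[m]$. A \emph{dyadic interval} is a set $I=\{a+1,\dots,a+2^\ell\}\subseteq[M]$ with $\ell\ge1$ and $a$ divisible by $2^\ell$. Its left and right halves are $I^-$ and $I^+$. The set $X_{M,m}$ consists of the following subsets of $[M]\times Q$:
\begin{enumerate}
\item the path points $P_t=[t]\times Q$, for $0\le t\le M$;
\item the point $W_I=P_a\cup(I^+\times Q)$, for each dyadic interval $I=\{a+1,\dots,b\}$;
\item the points $P_{t-1}\cup(\{t\}\times S)$, for each $t\in[M]$ and each row or column $S$ of $Q$.
\end{enumerate}
There are $M-1$ dyadic intervals, so $|X_{M,m}|\le2M+2Mm\le4Mm$. When $m=1$, the points of the third kind are path points, and $|X_{M,1}|\le2M$.

Fix a map $F:X_{M,m}\to\R^k$ that satisfies~\eqref{eq:dist} with $p=1$. For $t\in[M]$ and $J\subseteq[M]$, put
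\[
g_t=F(P_t)-F(P_{t-1}),\qquad \mu_J=\sum_{t\in J}\hat g_t\in\R^{2k}_{\ge0},\qquad \eta=\eps m .
\]
Note that $\|\mu_J\|_1\le(1+\eps)|J|m^2$. We first show that the two halves of a dyadic interval use nearly disjoint coordinates.

\begin{lemma}\label{lem:square}
Let $I$ be a dyadic interval and let $s=|I|m^2/2$. Then
\[
\|\mu_{I^-}-\mu_{I^+}\|_1\ge(2-4\eps)s\qquad\text{and}\qquad\|\mu_{I^-}\wedge\mu_{I^+}\|_1\le3\eps s .
\]
\end{lemma}

\begin{proof}
Let $I^-=\{t_0+1,\dots,t_1\}$ and $I^+=\{t_1+1,\dots,t_2\}$. The points $P_{t_0},P_{t_1},P_{t_2},W_I$, in this cyclic order, form a square with sides of length $s$ and diagonals of length $2s$. Consider the images of its sides,
\[
a=F(P_{t_1})-F(P_{t_0}),\quad b=F(P_{t_2})-F(P_{t_1}),\quad c=F(W_I)-F(P_{t_2}),\quad d=F(P_{t_0})-F(W_I).
\]
They sum to zero, and each has norm at most $(1+\eps)s$. The diagonals give $\|a+b\|_1\ge2s$ and $\|b+c\|_1\ge2s$. Proposition~\ref{prop:hlawka} yields $\|a+c\|_1\le4\eps s$. Hence
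\[
\|a-b\|_1\ge\|b+c\|_1-\|a+c\|_1\ge(2-4\eps)s .
\]
By telescoping, $a-b=\sum_{t\in I^-}g_t-\sum_{t\in I^+}g_t$. This is the image of $\mu_{I^-}-\mu_{I^+}$ under the linear contraction that sends $\hat x$ to $x$, which proves the first inequality. By~\eqref{eq:overlap}, the overlap is then at most $\frac12\bigl(2(1+\eps)s-(2-4\eps)s\bigr)=3\eps s$.
\end{proof}

Next we show that a single grid is spread over many coordinates. Let $\mathcal G_m$ be the family consisting of $\emptyset$, $Q$, the rows $R_1,\dots,R_m$ of $Q$, and its columns $C_1,\dots,C_m$.

\begin{lemma}\label{lem:grid}
Let $G:\mathcal G_m\to\R^K_{\ge0}$ satisfy $G(\emptyset)=0$ and~\eqref{eq:dist} with $p=1$, and let $\eta=\eps m$. Then there is a vector $z$ with
\[
0\le z\le G(Q),\qquad\|z\|_1\ge(1-3\eta)m^2,\qquad\|z\|_\infty\le1+\eta .
\]
Moreover, each entry $z(j)$ equals $G(S)(j)$ for some $S\in\mathcal G_m$.
\end{lemma}

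\begin{proof}
By~\eqref{eq:overlap}, for all $S,T\in\mathcal G_m$,
\begin{equation}\label{eq:grid}
|S\cap T|-\frac\eps2|S\triangle T|\le\|G(S)\wedge G(T)\|_1\le|S\cap T|+\frac\eps2(|S|+|T|).
\end{equation}
Put $x_a=G(R_a)\wedge G(Q)$ and $y_b=G(C_b)\wedge G(Q)$. Then~\eqref{eq:grid} gives
\[
\|x_a\|_1\ge m-\frac{\eta m}2,\qquad\|x_a\wedge x_{a'}\|_1\le\eta\quad(a\ne a'),\qquad\|x_a\wedge y_b\|_1\le1+\eta .
\]
Nonnegative reals satisfy $\max_as_a\ge\sum_as_a-\sum_{a<a'}\min(s_a,s_{a'})$. So the vector $\bar x=x_1\vee\dots\vee x_m$ has
\[
\|\bar x\|_1\ge m\Bigl(m-\frac{\eta m}2\Bigr)-\binom m2\eta\ge(1-\eta)m^2 .
\]
The same holds for $\bar y=y_1\vee\dots\vee y_m$. Let $z=\bar x\wedge\bar y$. Since $\bar x\vee\bar y\le G(Q)$ and $\eps\le\eta$,
\[
\|z\|_1=\|\bar x\|_1+\|\bar y\|_1-\|\bar x\vee\bar y\|_1\ge2(1-\eta)m^2-(1+\eps)m^2\ge(1-3\eta)m^2 .
\]
Finally, each entry $z(j)$ equals $\min(x_a(j),y_b(j))$ for some $a,b$. It is therefore at most $\|x_a\wedge y_b\|_1\le1+\eta$, and it equals one of $G(R_a)(j)$, $G(C_b)(j)$ and $G(Q)(j)$.
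\end{proof}

\begin{lemma}\label{lem:count}
The dimension $k$ satisfies $2k(1+\eta)\ge\bigl(1-3\eta-\tfrac32\eps L\bigr)Mm^2$.
\end{lemma}

\begin{proof}
For $t\in[M]$ and $S\in\mathcal G_m$, let $G_t(S)=\hat x$, where
\[
x=F\bigl(P_{t-1}\cup(\{t\}\times S)\bigr)-F(P_{t-1}).
\]
The map $G_t$ meets the hypotheses of Lemma~\ref{lem:grid}, and $G_t(Q)=\hat g_t$. Let $z_t\le\hat g_t$ be the vector given by that lemma.

For $J\subseteq[M]$, put $Z_J=\bigvee_{t\in J}z_t$, so that $Z_J\le\mu_J$. Every dyadic interval satisfies
\[
\|Z_I\|_1=\|Z_{I^-}\|_1+\|Z_{I^+}\|_1-\|Z_{I^-}\wedge Z_{I^+}\|_1 .
\]
Summing over all dyadic intervals and applying Lemma~\ref{lem:square},
\[
\|Z_{[M]}\|_1\ge\sum_t\|z_t\|_1-\sum_I\|\mu_{I^-}\wedge\mu_{I^+}\|_1\ge(1-3\eta)Mm^2-\tfrac32\eps LMm^2 .
\]
Here we used that the dyadic intervals of each of the $L$ possible lengths partition $[M]$. On the other hand, $Z_{[M]}$ has $2k$ entries, each at most $1+\eta$.
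\end{proof}

\subsection{Putting it together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{prop:ball}, we may assume $X\subset\ell_1^N$ with $N\le\binom n2$. This gives the bound $n^2$. By Proposition~\ref{prop:sch}, Theorem~\ref{th:sparse} applies to $d_i(u,v)=|u_i-v_i|$. The map $F(u)=(w_iu_i)_{i:\,w_i>0}$ satisfies~\eqref{eq:dist} and has $O(n/\eps)$ coordinates.

For the lower bound, note that $\eps\le1/10$, because $n\ge4$. Choose
\begin{equation}\label{eq:params}
m=\min\left\{\left\lfloor\frac1{10\eps}\right\rfloor,\left\lfloor\frac n4\right\rfloor\right\},\qquad M=\text{the largest power of two that is at most }\frac n{4m}.
\end{equation}
Then $|X_{M,m}|\le n$ and $\eta\le1/10$. Also $m\ge\min\{1/\eps,n\}/20$ and $M>n/(8m)$, so
\begin{equation}\label{eq:size}
Mm^2\ge\tfrac1{160}\min\{n/\eps,n^2\}.
\end{equation}
Since $\eps L\le\eps\log n\le1/5$, Lemma~\ref{lem:count} gives $2.2\,k\ge0.4\,Mm^2$. Thus
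\[
k\ge\frac{Mm^2}6\ge10^{-3}\min\{n/\eps,n^2\}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{th:large}}

\begin{theorem*}[Restated from Theorem~\ref{th:large}]
For all $n\ge4$ and $0<\eps\le1/3$, we have $k_1(n,\eps)\ge\frac1{12}n^{1-H_2(3\eps/2)}$.
\end{theorem*}

Let $M=2^L$ be the largest power of two that is at most $n/2$, so that $M>n/4$. The set $X_{M,1}$ has at most $n$ points. Let $F:X_{M,1}\to\R^k$ satisfy~\eqref{eq:dist}, and keep the notation of Section~\ref{sec:lb}.

\paragraph{The reduction.}
Alice holds a uniformly random $T\in[M]$. Let $T_1,\dots,T_L$ be the binary digits of $T-1$, most significant first. She sends a random message $Y\in[2k]\cup\{\bot\}$, where
\[
\Pr[Y=j\mid T=t]=\frac{\hat g_t(j)}{1+\eps}\qquad(j\in[2k])
\]
and the remaining probability goes to $\bot$. This is well defined because $\|\hat g_t\|_1\le1+\eps$. Bob holds an index $\ell$ and the side information $T_1,\dots,T_{\ell-1}$, and must guess $T_\ell$.

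\begin{lemma}\label{lem:bob}
For every $\ell$, Bob can guess $T_\ell$ with error probability at most $3\eps/2$.
\end{lemma}

\begin{proof}
The side information determines a dyadic interval $I$ on which $T$ is uniform, and $T_\ell$ specifies the half that contains $T$. Put $s=|I|/2$. Conditioned on $T\in I^\pm$, the law of $Y$ restricted to $[2k]$ is $\mu_{I^\pm}/((1+\eps)s)$. By Lemma~\ref{lem:square}, the total variation distance between the two conditional laws is at least
\[
\frac{(2-4\eps)s}{2(1+\eps)s}\ge1-3\eps .
\]
The two halves are equally likely, so the maximum likelihood guess errs with probability at most $3\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:large}]
Since $3\eps/2\le1/2$, Fano's inequality and Lemma~\ref{lem:bob} give
\[
H(T_\ell\mid Y,T_1,\dots,T_{\ell-1})\le H_2(3\eps/2).
\]
By the chain rule,
\[
\log(2k+1)\ge H(Y)\ge H(T)-H(T\mid Y)\ge L\bigl(1-H_2(3\eps/2)\bigr).
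\]
Therefore $3k\ge2k+1\ge M^{1-H_2(3\eps/2)}\ge\frac14n^{1-H_2(3\eps/2)}$.
\end{proof}

\section{From Coordinates to Cuts and to $\ell_p$}

Let $\operatorname{cut}(n,\eps)$ be the least $k$ with the following property: for every $\ell_1$ metric $d$ on at most $n$ points, some nonnegative combination $d'$ of $k$ cut metrics satisfies $d\le d'\le(1+\eps)d$.

\begin{theorem}\label{th:cuts}
For all $n\ge4$ and $0<\eps\le1/10$, we have $\operatorname{cut}(n,\eps)=\Theta(\min\{n/\eps,n^2\})$.
\end{theorem}

\begin{theorem}\label{th:lp}
For each $1<p<2$ there is $c_p>0$ such that for all $n\ge4$ and $0<\eps\le1$,
\[
c_p\min\{n,1/\eps\}^2\le k_p(n,\eps)\le Cn/\eps ,
\]
where $C$ is an absolute constant. The upper bound also holds for $p=2$.
\end{theorem}

Schechtman~\cite{Sch11} had extended~\cite{NR13} to $p<2$, with dimension linear in $n$ and polynomial in $1/\eps$. Theorems~\ref{th:main} and~\ref{th:lp} together show that, for fixed $1\le p<2$, we have $k_p(n,\eps)=\Omega(n^2)$ exactly when $\eps=O(1/n)$.

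\subsection{Upper bounds}

A finite $\ell_1$ metric is a nonnegative combination of cut metrics, obtained by thresholding its coordinates. Cut metrics have negative type, so Theorem~\ref{th:sparse} leaves $O(n/\eps)$ of them. Carath\'eodory's theorem for cones leaves at most $\binom n2$, with no error.

For $\ell_p$, use Propositions~\ref{prop:ball} and~\ref{prop:sch} to apply Theorem~\ref{th:sparse} to $d_i(u,v)=|u_i-v_i|^p$. The map $F(u)=(w_i^{1/p}u_i)_{i:\,w_i>0}$ has distortion at most $(1+\eps)^{1/p}\le1+\eps$.

\subsection{Lower bound for cuts}

Take $m$ and $M$ as in~\eqref{eq:params}, so that $\eta=\eps m\le1/10$, and put $\Lambda=6M$. Let $X$ consist of $M$ copies of $\mathcal G_m$ on disjoint sets of coordinates, where copy $t$ is scaled by $\Lambda^t$. The copies share the origin, so $|X|\le1+M(2m+1)\le n$.

Suppose that $k$ cuts $S_j$ with weights $w_j$ approximate the metric of $X$. Orient each cut so that the origin lies outside $S_j$. Then $F(x)=(w_j\one_{S_j}(x))_{j\le k}$ is nonnegative, fixes the origin, and satisfies~\eqref{eq:dist}. We may assume $k\le Mm^2$, since otherwise~\eqref{eq:size} already gives the bound.

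Apply Lemma~\ref{lem:grid} to $\Lambda^{-t}F$ on copy $t$. The resulting vector $z$ has $\|z\|_1\ge0.7m^2$ and $\|z\|_\infty\le1.1$, and each entry $z(j)$ is $0$ or $\Lambda^{-t}w_j$. The entries smaller than $1/(5M)$ sum to at most $0.2m^2$. Hence at least $m^2/2.2$ indices $j$ satisfy
\[
\frac{\Lambda^t}{5M}\le w_j\le1.1\,\Lambda^t .
\]
These ranges are disjoint for different $t$. So $k\ge Mm^2/2.2$, and~\eqref{eq:size} completes the proof of Theorem~\ref{th:cuts}. \qed

\subsection{Lower bound for $\ell_p$}

Fix $1<p<2$. In this subsection, $c$, $C$ and the constants implied by $\asymp$ are positive and depend only on $p$, and they may change from line to line. For real numbers, define
\[
\Phi(s,v)=\frac{|s+v|^p+|s-v|^p}2-|s|^p,\qquad\Delta(s,t)=|s|^p+|t|^p-\frac{|s+t|^p+|s-t|^p}2 .
\]

\begin{lemma}\label{lem:scalar}
For $v\ne0$ we have $\Phi(s,v)\asymp v^2(|s|+|v|)^{p-2}$. Also $\Delta(s,t)\asymp\min(|s|,|t|)^p$. Moreover, for all real $s,t,v,v'$,
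\begin{equation}\label{eq:scalar}
\Phi(s\pm t,v-v')\le\tfrac12\Delta(s,t)+C\bigl(\Phi(s,v)+\Phi(t,v')\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Both sides of the first two estimates are homogeneous of degree $p$. On the set $|s|+|v|=1$, $v\ne0$, the ratio $\Phi(s,v)/v^2$ is continuous, and it is positive by strict convexity. It tends to $p(p-1)/2$ as $v\to0$. This proves the first estimate.

For the second, it suffices to take $s=1\ge t>0$. By concavity of $x^{p/2}$, we have $\Delta(1,t)\ge1+t^p-(1+t^2)^{p/2}>0$. Also $\Delta(1,t)/t^p=1-\Phi(1,t)/t^p\to1$ as $t\to0$. Compactness gives the estimate.

For~\eqref{eq:scalar}, assume by symmetry that $|t|\le|s|$. Let $R=\max(|v|,|v'|)$, which we may take to be positive, and let $\Gamma=R^2(|s|+R)^{p-2}$. Since $p<2$ and $x\mapsto x^2(a+x)^{p-2}$ is increasing for each $a\ge0$, the first estimate gives
\[
\Phi(s,v)+\Phi(t,v')\ge c\,\Gamma,\qquad\Phi(s\pm t,v-v')\le CR^2(|s\pm t|+R)^{p-2}.
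\]
If $|t|\le|s|/2$, the last expression is at most $C\Gamma$. Otherwise we bound it by $CR^p$. For a small enough $\theta=\theta(p)>0$, this is at most $\frac12\Delta(s,t)$ when $R\le\theta|t|$. When $R>\theta|t|>\theta|s|/2$, it is at most $C\Gamma$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{th:lp}]
Let $\eta_0=\eta_0(p)>0$ be small, and put
\[
m=\min\{\lfloor\eta_0/\eps\rfloor,\lfloor(n-1)/4\rfloor\},\qquad\eta=\eps m\le\eta_0 .
\]
If $m\le1$, the claim is trivial for small $c_p$. Otherwise, let $X\subset\ell_p^{m^2}$ consist of $0$ and the vectors $\pm\one_S$, where $S$ ranges over the rows and columns of $Q$. Let $F:X\to\R^k$ satisfy~\eqref{eq:dist}, and translate it so that $F(0)=0$. It multiplies $p$-th powers of distances by factors in $[1,1+3\eps]$.

Write $F(\pm\one_S)=v_S\pm u_S$. The distances among $0$, $\one_S$ and $-\one_S$ give
\begin{equation}\label{eq:mid}
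m\le\|u_S\|_p^p\le m+3\eta,\qquad\sum_j\Phi(u_S(j),v_S(j))\le3\eta .
\end{equation}
Fix $S\ne T$. The average of the four numbers $\|\pm\one_S\pm\one_T\|_p^p$ is $2m-\kappa|S\cap T|$, where $\kappa=2-2^{p-1}>0$. The corresponding average for the images is $\|u_S\|_p^p+\|u_T\|_p^p-D+E$, where
\[
D=\sum_j\Delta(u_S(j),u_T(j)),\qquad E=\frac12\sum_j\sum_{\pm}\Phi\bigl(u_S(j)\pm u_T(j),\,v_S(j)-v_T(j)\bigr).
\]
Hence $\bigl|D-E-\kappa|S\cap T|\bigr|\le6\eta$. By~\eqref{eq:scalar} and~\eqref{eq:mid}, we have $0\le E\le D/2+C\eta$. It follows that
\[
\kappa|S\cap T|-6\eta\le D\le2\kappa|S\cap T|+C\eta .
\]
Put $U_S(j)=|u_S(j)|^p$, so that $\|U_S\wedge U_T\|_1\asymp D$ by Lemma~\ref{lem:scalar}. For small $\eta_0$, this overlap lies in $[c,C]$ for a row and a column. It is at most $C\eta$ for two distinct rows or two distinct columns.

Nonnegative integers $\alpha,\beta$ satisfy $\alpha\beta\le\one[\alpha\beta>0]+\alpha(\alpha-1)+\beta(\beta-1)$. Given nonnegative reals $s_1,\dots,s_m,t_1,\dots,t_m$, let $\alpha$ and $\beta$ count the $s_a$ and the $t_b$ above a threshold. Integrating over the threshold gives
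\[
\sum_{a,b}\min(s_a,t_b)\le\max_{a,b}\min(s_a,t_b)+\sum_{a\ne a'}\min(s_a,s_{a'})+\sum_{b\ne b'}\min(t_b,t_{b'}).
\]
Apply this with $s_a=U_{R_a}(j)$ and $t_b=U_{C_b}(j)$, and sum over $j\in[k]$. The maximum on the right is at most a row--column overlap, and hence at most $C$. We obtain
\[
cm^2\le Ck+2C\eta m^2 .
\]
For small enough $\eta_0$, this gives $k=\Omega_p(m^2)=\Omega_p(\min\{n,1/\eps\}^2)$.
\end{proof}

\end{document}
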